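\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\E}{\mathbb{E}}
\newcommand{\greedy}{\mathsf{Greedy}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\load}{\operatorname{load}}

\begin{document}
\title{Greedy on a Random Sample and\\ the Final Size of the $H$-free Process}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A simple way to build a maximal graph with no copy of a fixed graph $H$ is to scan the pairs of $n$ vertices in random order and keep each pair that creates no copy. This is the {\em $H$-free process}. For strictly $2$-balanced $H$, Bohman and Keevash~\cite{BK10} proved a lower bound on the degrees of the final graph and conjectured that it is tight up to a constant factor. To our knowledge, the conjecture had been proved only for cycles and $K_4$. We prove it in full. The proof uses the idea behind randomized composable core-sets~\cite{MZ15}: run the greedy algorithm on a random sample, and exploit the fact that an item it does not select has no effect on the run.

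More precisely, if $H$ has $v$ vertices and $k+1$ edges, then with high probability the process ends with maximum degree $O(n^{1-(v-2)/k}(\log n)^{1/k})$, and with $\Theta(n^{2-(v-2)/k}(\log n)^{1/k})$ edges. This determines the order of the final size for every clique. The same proof determines it for every strictly balanced uniform hypergraph with at least three edges and maximum codegree at least two, and it also bounds the independence number.
\end{abstract}

\section{Introduction}
Random greedy algorithms are a standard source of graphs that avoid a given substructure. Their early steps are well understood, because the graph built so far looks random. It is much harder to say when they stop. For the $H$-free process this question goes back to Erd\H{o}s, Suen and Winkler~\cite{ESW95}. For strictly $2$-balanced $H$, the power of $n$ in the answer has been known since 2001~\cite{OT01}, and the conjectured power of $\log n$ has been known as a lower bound since 2010~\cite{BK10}.

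We prove the matching upper bound, starting from an idea in distributed optimization. Mirrokni and Zadimoghaddam~\cite{MZ15} analyze a greedy algorithm on a random part of its input. Their argument rests on {\em consistency}: an item that the algorithm does not select can be deleted without changing the output. Whether an item would survive can therefore be studied in the run without that item. We apply this to a random sample of the possible edges that is slightly denser than the final graph. We first define the problem, and then describe the results.

\subsection{Preliminaries}\label{sec:prelim}
{\bf \noindent Strictly Balanced Hypergraphs.}
An {\em $r$-graph} is an $r$-uniform hypergraph, where $r\ge2$. Graphs are the case $r=2$. We write $v_F$ and $e_F$ for the numbers of vertices and edges of $F$. Throughout, $H$ is a fixed $r$-graph with $v$ vertices and $k+1\ge3$ edges, and $m=k/(v-r)$.

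\begin{definition}
$H$ is {\em strictly $r$-balanced} if $e_F-1<m(v_F-r)$ for every proper subgraph $F$ with $v_F>r$. It is {\em admissible} if, in addition, two of its edges share $r-1$ vertices.
\end{definition}

Every strictly $2$-balanced graph is admissible. Indeed, if its edges were pairwise disjoint, then $m\le1/2$, and any two of them would violate the definition. Cliques $K_s$ with $s\ge3$, cycles, and the graphs $K_{s,s}$ with $s\ge2$ are all strictly $2$-balanced.

An admissible $H$ has $m>1$, as we see by taking $F$ to be two edges that share $r-1$ vertices. It also has minimum degree at least two. If $v=r+1$, each vertex misses at most one edge. If $v\ge r+2$, deleting a vertex of degree $d$ gives $k-d<k-m$, so $d>1$.

\medskip
{\bf \noindent The $H$-free Process.}
Order the $r$-subsets of $[n]$ uniformly at random. Starting from the empty $r$-graph, add each one in turn unless it would complete a copy of $H$. Let $G_H(n)$ be the result. The {\em codegree} of an $(r-1)$-set is the number of edges containing it; for graphs this is the degree. Logarithms are natural, and {\em whp} means with probability tending to one. The conjectured density of $G_H(n)$ is, up to a constant,
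\[
p=\left(\frac{\log n}{n^{v-r}}\right)^{1/k}.
\]

{\bf \noindent The Random Sample.}
Put
\[
\omega=n^{1/(10k)},\qquad t=\left(\frac{\omega}{n^{v-r}}\right)^{1/k}.
\]
Since $1\le v-r\le k-1$, for large $n$ we have
\begin{equation}\label{eq:scales}
t=o(1),\qquad t/p\to\infty,\qquad t/p\le\omega^{1/2},\qquad np\ge\omega^{10}.
\end{equation}
Generate the order from independent uniform labels in $[0,1]$, and let $T$ consist of the $r$-sets with label at most $t$. The process scans $T$ first, in uniformly random order. Everything that it selects from $T$ belongs to $G_H(n)$. Our analysis never follows the process beyond $T$.

\subsection{Applications and Motivations}
The $H$-free process produces $H$-free graphs that have more edges and smaller independent sets than those given by the basic deletion method. It has led to lower bounds on Tur\'an numbers and off-diagonal Ramsey numbers~\cite{B09,BK10,BK21,FGM20}. For general $H$, these bounds use only an initial part of the process. An upper bound on the final size tells us whether more could be gained by following it to the end. Our result shows that the number of edges can grow by only a constant factor.

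There is a standard route to such a bound~\cite{BR00,OT01}. For $H=K_s$, it suffices to show that every set of $u=Cnp$ vertices contains a $K_{s-1}$, since such a set cannot lie in a neighborhood. A fixed set is expected to contain about $C^{s-2}u\log n$ of these cliques, and there are $n^{\Theta(u)}$ sets. We therefore need a Poisson-type bound on the probability of seeing no clique, with only a constant-factor loss in the exponent. The difficulty is that the edges of the process are dependent, and one new edge can ruin many partly built cliques at once.

\subsection{Our Contributions}
\begin{table}[h]
\centering
\begin{tabular}{|l|l|c|}
\hline
Forbidden $H$ & Earlier upper bound & Correct exponent\\ \hline\hline
$K_3$, $K_4$, cycles & $1/k$ \ \cite{B09,W14a,Wo10,P11,P14,W14b} & $1/k$\\ \hline
$K_s$, $s\ge5$ * & $1/(s-2)$ \ \cite{OT01} & $1/(\binom s2-1)$\\ \hline
$K_{s,s}$, $s\ge3$ * & $1/(s-1)$ \ \cite{OT01} & $1/(s^2-1)$\\ \hline
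Any strictly $2$-balanced graph * & $1/(\Delta(H)-1)$ \ \cite{OT01} & $1/k$\\ \hline
Any admissible $r$-graph * & $O(1)$ \ \cite{KOT16} & $1/k$\\ \hline
\end{tabular}
\caption{The exponent of $\log n$ in the number of edges of $G_H(n)$. The power of $n$ is always $r-(v-r)/k$, and $\Delta(H)$ is the maximum degree of $H$. The upper bounds in the starred rows are new. The matching lower bounds are from~\cite{BK10,BB16}.}
\label{tab:results}
\end{table}

Table~\ref{tab:results} compares our bounds with the best earlier ones that we know of. Our main result, Theorem~\ref{thm:main}, states that for every admissible $H$, whp $G_H(n)$ has maximum codegree $O(np)$ and has $\Theta(n^rp)$ edges. For $r=2$, this is the conjecture of Bohman and Keevash~\cite{BK10}. They proved that the minimum degree is $\Omega(np)$ whp, so all degrees are $\Theta(np)$. Theorem~\ref{thm:indep} bounds the independence number of $G_H(n)$ for the same class of $H$. For graphs, that bound was proved for cliques and cycles in~\cite{B09,BK10}.

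The proof has three parts. In Section~\ref{sec:greedy}, we study the random greedy algorithm on a system whose conflicts are locally tree-like. Until an item is selected, consistency lets us delete it, and after the deletion its neighbors behave like independent particles. This gives the survival rate of every item, and then the Poisson-type bound that we need. The bound tolerates an exceptional set $Z$ of items. Unselected items of $Z$ have no effect, and each selected one costs only $O(\log n)$ in the exponent.

In Section~\ref{sec:sample}, we show that the copies of $H$ in the sample $T$ form such a system. In Section~\ref{sec:size}, we show that for every candidate neighborhood of size $u$, an exceptional set of size $O(u)$ accounts for all short-range interactions between the structures that we want to build. Its cost, $O(u\log n)$, is of the same order as the cost of the union bound. A large constant $C$ pays for both.

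\subsection{Other Related Work}
{\bf The $H$-free Process:}
The final size was determined up to logarithmic factors for triangles in~\cite{ESW95}, for $K_4$ and $C_4$ by Bollob\'as and Riordan~\cite{BR00}, and for all strictly $2$-balanced graphs by Osthus and Taraz~\cite{OT01}. Bohman~\cite{B09} found its order for triangles, where the leading constant is now known too~\cite{BK21,FGM20}. The work closest to ours is that of Warnke~\cite{W14a} and Wolfovitz~\cite{Wo10} on $K_4$, and of Picollelli~\cite{P11,P14} and Warnke~\cite{W14b} on cycles. These papers also bound the degrees by excluding large neighborhoods, using arguments adapted to the particular $H$. For hypergraphs, the lower bound is due to Bennett and Bohman~\cite{BB16}. K\"uhn, Osthus and Taylor~\cite{KOT16} matched it up to logarithmic factors by bounding codegrees.

{\bf Greedy Algorithms on Random Samples:}
Consistency is the first of the two properties that define a nice algorithm in~\cite{MZ15}. Barbosa et al.~\cite{BENW15} used it independently for the same purpose. Deleting a vertex to obtain a recursion is also familiar from the study of random greedy algorithms under large girth~\cite{GG10,NV21}, and Wolfovitz~\cite{Wo09} used a branching approximation for the $H$-free process. Our Lemma~\ref{lem:rate} is an estimate of the kind obtained in~\cite{BK10,BB16} by the differential equation method. Lemma~\ref{lem:clocks} is a form of Meyer's time-change theorem (see~\cite{BN88}). We prove both from scratch. The closure argument in Section~\ref{sec:sample} follows Shelah and Spencer~\cite{SS88}. The use of maximal disjoint families in Section~\ref{sec:size} follows~\cite{ET90,S90,K95}, and deletion arguments also appear in~\cite{W14a}.

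\subsection{More Notation}\label{sec:notation}
A {\em system} is a finite set $T$ of {\em items} together with a family of $(k+1)$-subsets, called {\em conflicts}. In our application, the items are the edges of the sample and the conflicts are the copies of $H$ in it. Algorithm $\greedy$ gives the items independent $\mathrm{Exp}(1)$ arrival times, and selects an arriving item unless it would complete a conflict. Let $I_s$ be the set selected by time $s$. The {\em run} is the trajectory $(I_s)_{s\ge0}$.

An item $y\notin I_s$ is {\em open} if $I_s\cup\{y\}$ contains no conflict, that is, if it would survive on arriving now. The run is a Markov chain in which each open item is selected at rate one. Let $\tau_y$ be the time at which $y$ stops being open. If $y$ is not selected at that time, we say that it is {\em closed}.

An open item $w\ne y$ is a {\em threat} to an open item $y$ if there is a conflict $f$ with $\{y,w\}\subseteq f\subseteq I_s\cup\{y,w\}$. Thus $y$ is closed exactly when one of its threats is selected. For $Z\subseteq T$, the threat is {\em $Z$-free} if $f$ can be chosen disjoint from $Z$. For $s\le\tau_y$, let $\Lambda_y(s)$ be the integral over $[0,s]$ of the number of threats to $y$. Define $\Lambda^Z_y(s)$ in the same way using only $Z$-free threats.

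Until an item $g$ is selected, the run agrees with the run of $\greedy$ on $T-g$. We use this consistency property in the following form:
\begin{equation}\label{eq:consistent}
\text{while $g\notin I_s$, every threat $w\ne g$ to an item $y\ne g$ is $\{g\}$-free.}
\end{equation}

Let $N_Z[y]$ be the union of $\{y\}$ and all conflicts that contain $y$ and are disjoint from $Z$. A set $S$ is {\em $Z$-scattered} if the sets $N_Z[y]$, $y\in S$, are pairwise disjoint.

\begin{definition}\label{def:tree}
A system is {\em $(D,K)$-tree-like} if $|T|\le D^K$ and every item $g$ satisfies the following.
\begin{itemize}
\item The number of conflicts containing $g$ is within $D^{2/3}$ of $D$.
\item There is a family $\cL_g$ of all but at most $K$ of these conflicts such that the sets $f-g$, $f\in\cL_g$, are pairwise disjoint and their union is $\{g\}$-scattered.
\end{itemize}
\end{definition}

Besides the Chernoff and Bernstein inequalities, we use three standard tools. For the first two, take a family of subsets of a ground set, and sample the elements independently. Let $\nu$ be the expected number of members contained in the sample. Let $\Delta$ be the expected number of ordered pairs of distinct, intersecting members contained in it.
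\begin{itemize}
\item {\em Janson's inequality}~\cite{JLR00}. The sample contains no member with probability at most $e^{-\nu+\Delta/2}$.
\item {\em The disjointness lemma}~\cite{ET90}. The expected number of collections of $\ell$ pairwise disjoint members contained in the sample is at most $\nu^\ell/\ell!\le(e\nu/\ell)^\ell$.
\item {\em The Kim--Vu inequality}~\cite{KV00}. Let $Y$ be a multilinear polynomial of degree $k$, with positive coefficients, in $N$ independent $0$--$1$ variables. Let $E'$ be the largest expectation of a partial derivative of positive order, and let $E=\max(\E Y,E')$. For $\beta>1$, the probability that $|Y-\E Y|>8^k\sqrt{k!}\,\beta^k\sqrt{EE'}$ is $O(e^{-\beta}N^{k-1})$.
\end{itemize}

\section{Random Greedy on Tree-like Systems}\label{sec:greedy}
In this section, $k\ge2$ and $K$ are fixed and $D\to\infty$. We show that, among many well-separated sets of items, $\greedy$ is extremely likely to select one in full. Put
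\[
\gamma=\frac1{20k^2},\qquad a_*=\left(\frac{\gamma\log D}{D}\right)^{1/k}.
\]

\begin{theorem}\label{thm:hit}
There is a constant $L=L(k,K)$ such that every $(D,K)$-tree-like system has an event $\cG$, determined by the run and of probability $1-o(1)$, with the following property. Let $Z\subseteq T$, and let $X_1,\dots,X_M$ be pairwise disjoint $j$-subsets of $T\setminus Z$ whose union is $Z$-scattered. If $\mu:=M(a_*/e)^j\ge L|Z|\log D$, then
\[
\Pr[\,\cG\text{ holds and no $X_i$ is selected in full}\,]\le2e^{-\mu/8}.
\]
\end{theorem}

The event $\cG$ does not depend on $Z$ or on the sets $X_i$. Its failure probability will therefore stay outside our union bounds.

\begin{proof}
We first extract independent random variables from the run. Let $S$ be a $Z$-scattered set, which for now may intersect $Z$. Take $\mathrm{Exp}(1)$ variables $E_y,E'_y$ for $y\in S$, independent of each other and of the run. Define the {\em clocks} of $(S,Z)$ by
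\begin{align*}
\alpha_y&=\tau_y+E_y\cdot\mathbf 1[y\text{ is not selected}],\\
\xi_y&=\Lambda^Z_y(\tau_y)+E'_y\cdot\mathbf 1[y\text{ is not closed by a $Z$-free threat}].
\end{align*}

\begin{lemma}\label{lem:clocks}
The $2|S|$ clocks are independent $\mathrm{Exp}(1)$ variables.
\end{lemma}
\begin{proof}
Fix $b_y,b'_y\ge0$. Start the chain from an arbitrary state, with open set $O$, and define the clocks of $S\cap O$ from that start. We show by induction on $|O|$ that
\[
\E\exp\Big(-\sum_{y\in S\cap O}(b_y\alpha_y+b'_y\xi_y)\Big)=P,
\qquad\text{where } P=\prod_{y\in S\cap O}\frac1{(1+b_y)(1+b'_y)}.
\]
For the initial state, this is the required Laplace transform. The case $O=\emptyset$ is trivial.

Let $c_y$ be the current number of $Z$-free threats to $y$, and let $\rho=\sum_{y\in S\cap O}(b_y+b'_yc_y)$. The wait until the next selection contributes a factor $|O|/(|O|+\rho)$. The selected item $w$ is uniform in $O$ and independent of the wait.

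Given $w$, the items of $S$ that stay open contribute their factors in $P$, by induction. Those that stop being open contribute the same factors through $E_y$ and $E'_y$, with two exceptions. The factor $1/(1+b_y)$ is missing if $w=y$, and the factor $1/(1+b'_y)$ is missing if $w$ is a $Z$-free threat to $y$. In both cases $w\in N_Z[y]$, so at most one factor is missing. The average contribution over $w$ is thus $P(|O|+\rho)/|O|$, which completes the induction.
\end{proof}

Next we describe the typical run. Define $a$, $q$ and $A$ by
\[
a(0)=0,\qquad a'(s)=q(s)=e^{-s-A(s)},\qquad A(s)=Da(s)^k.
\]
One should think of $a(s)$ and $q(s)$ as the probabilities that an item is selected and open, respectively, at time $s$. Separating variables gives $\int_0^{a(s)}e^{Dz^k}dz=1-e^{-s}$. Also, $\int_0^{a_*}e^{Dz^k}dz\le a_*D^\gamma=D^{-1/k+\gamma+o(1)}$. Hence, for large $D$, there is a time $\theta\le D^{-1/(2k)}$ with $a(\theta)=a_*$ and $A(\theta)=\gamma\log D$. For $s\le\theta$, put
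\[
\psi(s)=a_*/q(s)\le a_*e^\theta D^\gamma=o(1).
\]

\begin{lemma}\label{lem:rate}
Whp, $|\Lambda_y(s)-A(s)|\le1/2$ for all items $y$ and all $s\le\min(\tau_y,\theta)$.
\end{lemma}

Say that an item $y\ne g$ is {\em closed through $g$} if it is closed at a time $\tau_y\le\theta$, and some conflict $f\supseteq\{g,y\}$ has $f-y\subseteq I_{\tau_y}$. Let $\load(g)$ be the sum of $\psi(\tau_y)$ over all such $y$. An unselected item has load zero.

\begin{lemma}\label{lem:load}
For a suitable $L=L(k,K)$, whp $\load(g)\le(L/8)\log D$ for all items $g$.
\end{lemma}

We deduce the theorem first and prove these two lemmas afterwards. Let $\cG$ be the event that both conclusions hold. Use the clocks of $(S,Z)$, where $S=\bigcup_iX_i$. Call $y\in S$ {\em lucky} if $\alpha_y\le\theta$ and $\xi_y>A(\alpha_y)+1$. By Lemma~\ref{lem:clocks}, items are lucky independently, each with probability
\[
\int_0^\theta e^{-s}e^{-A(s)-1}\,ds=a_*/e.
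\]
So, except with probability $e^{-\mu/8}$, at least $\mu/2$ of the sets $X_i$ consist of lucky items.

Let $B$ be the set of items of $S$ that are closed by time $\theta$, but not by a $Z$-free threat. We claim that
\begin{equation}\label{eq:lucky}
\text{on $\cG$, every lucky item is selected or lies in $B$.}
\end{equation}
Indeed, a lucky $y$ has $\tau_y\le\alpha_y\le\theta$. If it were closed by a $Z$-free threat, we would have $\xi_y=\Lambda^Z_y(\tau_y)\le A(\tau_y)+1\le A(\alpha_y)+1$, a contradiction.

It remains to bound the number $R$ of lucky items in $B$. Condition on a run in $\cG$; this determines $B$. Since $S\cap Z=\emptyset$, every $y\in B$ is closed through some item of $Z$. Therefore $\sum_{y\in B}\psi(\tau_y)\le|Z|(L/8)\log D\le\mu/8$. For $y\in B$, we have $\alpha_y=\tau_y+E_y$ and $\xi_y\le A(\tau_y)+1+E'_y$. The items of $B$ are thus lucky independently, and $y$ is lucky with conditional probability at most
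\[
\int_{\tau_y}^\theta e^{-(s-\tau_y)}e^{-(A(s)-A(\tau_y))}\,ds\le\frac{a_*}{q(\tau_y)}=\psi(\tau_y).
\]
It follows that the conditional expectation of $e^R$ is at most $e^{(e-1)\mu/8}\le e^{\mu/4}$. Hence $R\ge\mu/2$ has conditional probability at most $e^{-\mu/4}$. If at least $\mu/2$ sets consist of lucky items and $R<\mu/2$, then one of these sets avoids $B$. By~\eqref{eq:lucky}, it is selected in full.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:rate}]
Put $\eta_0=D^{-1/(5k)}$ and $\eta(s)=\eta_0e^{3kA(s)}$. For $s\le\theta$, we have
\begin{equation}\label{eq:eta}
\theta=o(\eta_0),\qquad \eta(s)\le D^{-1/(20k)},\qquad \int_0^s2k\,\eta(z)A'(z)\,dz\le\tfrac23\eta(s).
\end{equation}
We prove the stronger bound $|\Lambda_y(s)-A(s)|<\eta(s)$.

Fix an item $g$, and let $S_g$ be the union of the conflicts in $\cL_g$. This set contains $g$. It is $\{g\}$-scattered, because $N_{\{g\}}[g]=\{g\}$ and $g$ lies in no other set $N_{\{g\}}[y]$. We use the clocks of $(S_g,\{g\})$.

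Let $\Gamma$ be either of the functions $\Gamma_\pm=A\pm\frac32\eta$. At time $s$, call $y\in S_g-g$
\begin{itemize}
\item {\em $\Gamma$-open} if $\alpha_y>s$ and $\xi_y\ge\Gamma(s)$, and
\item {\em $\Gamma$-selected} if $\alpha_y\le s$ and $\xi_y\ge\Gamma(\alpha_y)$.
\end{itemize}
The probabilities of these events are within a factor $e^{3\eta(s)/2}$ of $q(s)$ and $a(s)$, respectively. Call $f\in\cL_g$ {\em $\Gamma$-ready} if one item of $f-g$ is $\Gamma$-open and the other $k-1$ are $\Gamma$-selected. Since $A'=kDa^{k-1}q$, this has probability $(1\pm2k\eta(s))A'(s)/D$.

Let $Y_\Gamma(s)$ be the integral over $[0,s]$ of the number of $\Gamma$-ready conflicts. By~\eqref{eq:eta} and $|\cL_g|=(1+O(D^{-1/3}))D$,
\[
|\E Y_\Gamma(s)-A(s)|\le\tfrac23\eta(s)+o(\eta_0).
\]
The variable $Y_\Gamma(s)$ is a sum of independent terms in $[0,\theta]$, one for each $f$, and its mean is $O(\log D)$. By Bernstein's inequality, it deviates from its mean by more than $\eta_0/10$ with probability at most
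\[
2\exp\big(-\Omega(\eta_0^2/(\theta\log D))\big)\le\exp\big(-D^{1/(10k)-o(1)}\big).
\]
Both $Y_\Gamma$ and its mean are $2D$-Lipschitz in $s$. Take a union bound over a grid of spacing $D^{-2}$, both choices of $\Gamma$, and all $g$. Whp, for all $g$ and all $s\le\theta$,
\begin{equation}\label{eq:Y}
|Y_{\Gamma_\pm}(s)-A(s)|\le\tfrac45\eta(s).
\end{equation}

Assume~\eqref{eq:Y}, and suppose that the stronger bound fails. By continuity, there is a first time $\sigma\le\theta$ at which some $g$ with $\tau_g\ge\sigma$ has $|\Lambda_g(\sigma)-A(\sigma)|\ge\eta(\sigma)$. Before time $\sigma$ the item $g$ is unselected, so~\eqref{eq:consistent} applies. It has two consequences for $y\in S_g-g$. First, at most one threat to $y$ is not $\{g\}$-free, so
\begin{equation}\label{eq:sandwich}
\Gamma_-(s)<\Lambda_y^{\{g\}}(s)<\Gamma_+(s)\qquad\text{whenever $s<\sigma$ and $s\le\tau_y$.}
\end{equation}
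Second, if $y$ is closed before time $\sigma$, then it is closed by a $\{g\}$-free threat, and so $\xi_y<\Gamma_+(\tau_y)$.

Let $s<\sigma$. By~\eqref{eq:sandwich} and the definition of the clocks, if $y$ is open at time $s$ then it is $\Gamma_-$-open, and if $y\in I_s$ then it is $\Gamma_-$-selected. Conversely, suppose that $y$ is $\Gamma_+$-open or $\Gamma_+$-selected at time $s$. Since $\Gamma_+$ is increasing and $\tau_y\le\alpha_y$, the second consequence shows that $y$ has not been closed by time $s$. It is therefore open in the first case and selected in the second.

The sets $f-g$ are disjoint, so different conflicts of $\cL_g$ give different threats to $g$. The other conflicts give at most $K$ threats. Hence
\[
Y_{\Gamma_+}(\sigma)\le\Lambda_g(\sigma)\le Y_{\Gamma_-}(\sigma)+K\theta.
\]
With~\eqref{eq:Y}, this gives $|\Lambda_g(\sigma)-A(\sigma)|<\eta(\sigma)$, a contradiction.
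\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:load}]
Fix $g$, and use the clocks of $(S_g,\{g\})$ again. For $f\in\cL_g$ and $y\in f-g$, put $s_y=\max_{z\in f-y}\alpha_z$. Consider the event
\begin{equation}\label{eq:loadevent}
s_y\le\theta,\qquad \alpha_y\ge s_y,\qquad \xi_y\ge A(s_y)-1,\qquad
\xi_z\ge A(\alpha_z)-1\ \text{ for all }z\in f\setminus\{g,y\}.
\end{equation}
Let $W_f$ be the sum of $\psi(s_y)$ over the items $y\in f-g$ for which it holds.

Given $\alpha_g$, the variables $W_f$ are independent and lie in $[0,1]$. Each $z\in f\setminus\{g,y\}$ satisfies $\alpha_z\le\theta$ and $\xi_z\ge A(\alpha_z)-1$ with probability at most $ea_*$. Given the clocks of $f-y$, the two conditions on the clocks of $y$ hold with probability at most $eq(s_y)=ea_*/\psi(s_y)$. Thus $\E[W_f\mid\alpha_g]\le k(ea_*)^k$. For $W=\sum_fW_f$, we obtain
\[
\E e^W\le\exp\big((e-1)\cdot2D\cdot k(ea_*)^k\big)=D^{O(1)}.
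\]
By Markov's inequality and a union bound over at most $D^K$ items, whp $W=O(\log D)$ for every $g$.

We finish by showing that $\load(g)\le W+K$ whenever the conclusion of Lemma~\ref{lem:rate} holds. Each conflict accounts for at most one item closed through $g$, so the conflicts outside $\cL_g$ contribute at most $K$. An item $z\in S_g-g$ shares at most $K+1$ conflicts with $g$, and each gives at most one threat to $z$ at any time. Hence, for $s\le\min(\tau_z,\theta)$,
\[
\Lambda_z^{\{g\}}(s)\ge\Lambda_z(s)-(K+1)\theta\ge A(s)-1.
\]
Now let $y$ be closed through $g$ by a conflict $f\in\cL_g$. All items $z\in f-y$ are selected, so $\alpha_z=\tau_z$. Since $y$ was open before time $\tau_y$, we have $s_y=\tau_y$. The last display then gives~\eqref{eq:loadevent}, so $\psi(\tau_y)$ is counted in $W_f$.
\end{proof}

\section{The Random Sample is Tree-like}\label{sec:sample}
From now on, $H$ is admissible and implicit constants depend only on $H$. We identify a copy of $H$ with its edge set. Let $D$ be $t^k$ times the number of copies of $H$ on $[n]$ that contain a given $r$-set. Then
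\begin{equation}\label{eq:D}
D=\Theta(\omega),\qquad \log D=\Theta(\log n),\qquad ta_*=\Theta(p).
\end{equation}

\begin{theorem}\label{thm:sample}
There is a constant $K=K(H)$ such that whp the sample $T$, with its copies of $H$ as conflicts, is $(D,K)$-tree-like.
\end{theorem}

\begin{proof}
To {\em attach} a copy $f$ of $H$ to an $r$-graph $G$ on a subset of $[n]$ means to replace $G$ by $G\cup f$, where $f$ shares at least one edge with $G$. Vertices and edges of $G$ are {\em old}, and the others are {\em new}. The step is {\em null} if $f\subseteq G$, {\em free} if $f$ has exactly $r$ old vertices, and {\em degenerate} otherwise. A free step has exactly one old edge. The {\em weight} of a step with $i$ new vertices and $i'$ new edges is $n^it^{i'}$.

Fix a starting $r$-graph of bounded size. Sequences of boundedly many attachments fall into $O(1)$ isomorphism types relative to it. For each type, the expected number of sequences whose new edges all lie in $T$ is at most the product of the weights.

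\begin{lemma}\label{lem:attach}
\begin{enumerate}
\item[(a)] Null steps have weight $1$, free steps have weight $\omega$, and degenerate steps have weight at most $\omega^{-9}$.
\item[(b)] After any sequence of null and free steps from $G$, every copy of $H$ in the resulting $r$-graph either lies in $G$ or is one of the attached copies.
\end{enumerate}
\end{lemma}
\begin{proof}
(a) Only the last claim needs proof. The old vertices and edges of $f$ form a proper subgraph $F$ of $f$ with $v_F>r$ and $e_F\ge1$. The weight is
\[
n^{v-v_F}t^{k+1-e_F}\le\omega\cdot n^{(e_F-1)/m-(v_F-r)}.
\]
The last exponent is negative and is a multiple of $1/k$. So the weight is at most $\omega n^{-1/k}=\omega^{-9}$.

(b) It suffices to consider one free step, which attaches $f$ along an old edge $y$. Let $f'$ be a copy in $G\cup f$ that is not in $G$. It has $i$ new vertices, where $1\le i\le v-r$. The edges of $f'$ that meet these vertices, together with $y$, form a subgraph of $f$ on $r+i$ vertices. So there are at most $mi$ such edges, with equality only if they are all of $f-y$. The other edges of $f'$ lie on its $v-i\ge r$ old vertices, so there are at most $1+m(v-i-r)$ of them.

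The two bounds add up to $k+1$, so both are tight and $f-y\subseteq f'$. Since $H$ has minimum degree at least two, $f-y$ covers all vertices of $f$. The old vertices of $f'$ are therefore those of $y$, and $f'=f$.
\end{proof}

For an $r$-set $g$, the number of copies of $H$ in $T\cup\{g\}$ that contain $g$ is a polynomial of degree $k$ with mean $D$. By the computation in (a), every partial derivative of positive order has expectation $O(1)$. The Kim--Vu inequality with $\beta=\log^2n$ gives the first property in Definition~\ref{def:tree} for all $g$, whp.

For the second property, define a {\em round} to be a sequence of at most four attachments of copies in $T$, at least one of which is degenerate. The product of the weights in a round is at most $\omega^{-6}$. So the expected number of sequences of $2rk$ rounds that start from a single edge is $O(n^r\omega^{-12rk})=o(1)$. Assume that there are none.

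Starting from $g\in T$, perform rounds for as long as possible. We reach an $r$-graph $G_g$ of bounded size from which no round can start. Let $\cL_g$ consist of the copies in $T$ that contain $g$ and do not lie in $G_g$. Only $O(1)$ copies through $g$ are omitted. By Lemma~\ref{lem:attach}(b), in any sequence of at most four attachments to $G_g$ within $T$, a step is free unless its copy lies in $G_g$ or repeats an earlier copy.

Take $f,f'\in\cL_g$, possibly equal, and attach them in turn. The first step is free, and so is the second if $f'\ne f$. Thus $f-g$ and $f'-g$ contain no edge of $G_g$, and they are disjoint if $f\ne f'$.

Suppose that distinct items $y\in f-g$ and $y'\in f'-g$ have $N_{\{g\}}[y]\cap N_{\{g\}}[y']\ne\emptyset$. Then $T-g$ contains copies $h\ni y$ and $h'\ni y'$, possibly equal, that share an edge. Attach $h$ and then $h'$. The copy $h$ is not in $G_g$ and differs from $f$ and $f'$, so its step is free. Hence $y'\notin h$ and $h'\ne h$. The step for $h'$ is then free for the same reason. But $h'$ has two old edges, namely $y'$ and an edge of $h$. This contradiction proves the second property. Finally, $|T|\le n^r\le D^K$ for a large constant $K$.
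\end{proof}

\section{The Final Size of the $H$-free Process}\label{sec:size}
We now combine Theorems~\ref{thm:hit} and~\ref{thm:sample}.

\begin{theorem}\label{thm:main}
Let $H$ be an admissible $r$-graph with $v$ vertices and $k+1$ edges; for $r=2$, this is any strictly $2$-balanced graph. There is a constant $C=C(H)$ such that whp every codegree of $G_H(n)$ is at most
\[
Cnp=C\,n^{1-(v-r)/k}(\log n)^{1/k}.
\]
Moreover, whp $G_H(n)$ has $\Theta\big(n^{r-(v-r)/k}(\log n)^{1/k}\big)$ edges.
\end{theorem}

\begin{proof}
Let $u=\lceil Cnp\rceil$, where $C\ge1$ will be chosen later. Implicit constants do not depend on $C$, and $n$ is large in terms of $C$. By~\eqref{eq:scales}, $\omega^{10}\le u\le nt=o(n)$.

Choose a set $Q$ of $r-1$ vertices of $H$ that has codegree $d\ge2$. Call the $d$ vertices that extend $Q$ to an edge the {\em roots}. Let $J$ consist of the $j=k+1-d$ edges that do not contain $Q$. Since $H$ has minimum degree at least two, every vertex outside $Q$ lies in an edge of $J$. In particular, $j\ge1$.

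Fix an $(r-1)$-set $x\subseteq[n]$ and a $u$-set $U\subseteq[n]\setminus x$. The $r$-sets $x\cup\{b\}$ with $b\in U$ are the {\em star edges}. Fix a bijection from $Q$ to $x$. Assign pairwise disjoint classes to the other vertices of $H$: each root gets $\lfloor u/d\rfloor$ elements of $U$, and each remaining vertex gets $\lfloor n/(2v)\rfloor$ elements outside $U\cup x$. Choosing one element from every class embeds $H$. The image $X$ of $J$ is called a {\em placement}, and we write $X^*$ for the image of $H$. Different choices give different placements. No edge of $X$ contains $x$, and $X^*\setminus X$ consists of $d$ star edges. So an $H$-free $r$-graph that contains a placement cannot contain all the star edges.

Let $\lambda$ be the expected number of placements in $T$. Using $u\le nt$ for the upper bound, and $n^{v-r}p^k=\log n$ and $d\ge2$ for the lower bound, we have
\begin{equation}\label{eq:lambda}
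\lambda=\Theta\big(u^dn^{v-r+1-d}t^j\big),\qquad
\lambda\le u\omega,\qquad
\lambda\,(p/t)^j=\Omega(Cu\log n).
\end{equation}
In particular, $\lambda/(u\log n)\to\infty$.

\begin{lemma}\label{lem:family}
With probability at least $1-2n^{-3u}$, there is a set $Z\subseteq T$ with $|Z|\le25k(k+1)u$ such that $T\setminus Z$ contains at least $\lambda/20$ pairwise edge-disjoint placements whose union is $Z$-scattered.
\end{lemma}
\begin{proof}
We first find many edge-disjoint placements. If distinct placements $X$ and $X'$ share an edge $y$, then $X^*$ and $X'^*$ share the vertices of $x\cup y$, of which there are at least $r+1$. So attaching $X'^*$ to $X^*$ is degenerate. In such a step, each new star edge has its own new vertex, for which there are at most $u\le nt$ choices. This supplies the factor $t$ that the weight assigns to that edge. Hence, for the family of placements, $\Delta=O(\lambda\omega^{-9})=o(\lambda)$.

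Every edge of $J$ has at least two vertices outside $Q$. So a given $r$-set lies in an $O(u^{-2})$ fraction of the placements. Fix a family of $i\le\lambda/10$ edge-disjoint placements. Only an $O(\lambda/u^2)=o(1)$ fraction of all placements share an edge with it. By Janson's inequality, $T$ contains none of the remaining placements with probability at most $e^{-\lambda/2}$. This event is independent of whether the fixed family lies in $T$. Thus the probability that $T$ has a maximal edge-disjoint family of at most $\lambda/10$ placements is at most
\[
e^{-\lambda/2}\sum_{i\le\lambda/10}\frac{\lambda^i}{i!}\le e^{-\lambda/2}(10e)^{\lambda/10}\le e^{-\lambda/6}\le n^{-3u}.
\]

Next we choose $Z$. An {\em obstruction} is an edge set $X\cup f\cup f'\cup X'$, where
\begin{itemize}
\item $X$ and $X'$ are placements, possibly equal,
\item $f$ and $f'$ are copies of $H$, possibly equal, that share an edge and contain no star edge, and
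\item there are distinct edges $y\in X\cap f$ and $y'\in X'\cap f'$.
\end{itemize}
Start from $X^*$, and attach $f$, $f'$ and $X'^*$ in this order. We claim that some step is degenerate. Otherwise, by Lemma~\ref{lem:attach}(b), each step is free unless it repeats an earlier copy. Note that $f$ and $f'$ differ from $X^*$ and $X'^*$, which contain star edges. If $X'\ne X$, then the last step is free, although all vertices of $x\cup y'$ are old. This is impossible. If $X'=X$, then $y'\notin f$, because the step for $f$ is free. So $f'\ne f$, and the step for $f'$ is free. This is also impossible, since $f'$ contains both $y'$ and an edge of $f$.

The product of the three weights is therefore at most $\omega^{-7}$. The only vertices of $X^*$ in $U$ are the images of the roots. So, again, each star edge outside $X^*$ has its own vertex outside $X^*$, with at most $nt$ choices. The expected number of obstructions in $T$ is thus $O(\lambda\omega^{-7})=O(u\omega^{-6})$. By the disjointness lemma, $T$ contains $6ku$ edge-disjoint obstructions with probability at most $(\omega^{-5})^{6ku}=n^{-3u}$.

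Suppose that neither of the two unlikely events occurs. Let $Z$ consist of the star edges in $T$ and the edges of a maximal edge-disjoint family of obstructions in $T$. Then $|Z|\le u+6ku\cdot4(k+1)\le25k(k+1)u$, and $T\setminus Z$ contains no obstruction. Take more than $\lambda/10$ edge-disjoint placements in $T$, and discard those that meet $Z$. At least $\lambda/10-|Z|\ge\lambda/20$ remain. If two distinct edges $y,y'$ in their union had $N_Z[y]\cap N_Z[y']\ne\emptyset$, we would get an obstruction in $T\setminus Z$. So the union is $Z$-scattered.
\end{proof}

There are at most $n^{u+r-1}$ pairs $(x,U)$. Hence whp $T$ is tree-like and satisfies Lemma~\ref{lem:family} for every pair. Fix such a $T$, and let $\cG$ be the event of Theorem~\ref{thm:hit}. For each pair, \eqref{eq:D} and~\eqref{eq:lambda} show that its placements have
\[
\mu\ge\frac\lambda{20}\Big(\frac{a_*}e\Big)^j=\Omega\big(\lambda(p/t)^j\big)=\Omega(Cu\log n).
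\]
On the other hand, $L|Z|\log D=O(u\log n)$. Choose $C$ so large that $\mu\ge L|Z|\log D$ and $\mu\ge24u\log n$. By Theorem~\ref{thm:hit}, the probability that some pair has no placement selected in full is at most
\[
\Pr[\cG\text{ fails}]+n^{u+r-1}\cdot2n^{-3u}=o(1).
\]
Thus whp $G_H(n)$ contains a placement for every pair $(x,U)$. Since it is $H$-free, no set $x$ has codegree $u$ or more. This proves the codegree bound, and so $G_H(n)$ has $O(n^rp)$ edges.

The matching lower bound is known~\cite{BK10,BB16}, and we include a short derivation. Whp $T$ is tree-like and $|T|=\Theta(n^rt)$. Each set $N_\emptyset[y]$ meets $O(D^2)$ others, so $T$ can be partitioned into $O(D^2)$ classes that are $\emptyset$-scattered. The classes of size at least $|T|/D^3$ cover $(1-o(1))|T|$ items. In each of them, the number of lucky items is binomial with mean $\Omega(n^rp/D^3)\ge\sqrt n$. Whp all these numbers are at least half their means. For $Z=\emptyset$, the set $B$ in~\eqref{eq:lucky} is empty, so on $\cG$ every lucky item is selected. This gives $\Omega(|T|a_*)=\Omega(n^rp)$ edges.
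\end{proof}

\subsection{Independent Sets}
A set of vertices is {\em independent} if it contains no edge. The same argument, with single edges in place of placements, bounds the size of such sets.

\begin{theorem}\label{thm:indep}
For every admissible $r$-graph $H$, whp every independent set of $G_H(n)$ has $O\big((p^{-1}\log n)^{1/(r-1)}\big)$ vertices.
\end{theorem}
\begin{proof}
Let $u=\lceil C(p^{-1}\log n)^{1/(r-1)}\rceil$, fix a $u$-set $U$, and put $\lambda=\binom urt$. By~\eqref{eq:scales}, for large $n$ we have $u/n\le\omega^{-9}$ and $\lambda\le u\omega$, and also $\lambda/(u\log n)\to\infty$. Except with probability $e^{-\lambda/8}\le n^{-3u}$, the set $U$ spans at least $\lambda/2$ edges of $T$.

An obstruction is now a union $f\cup f'$ of two copies of $H$, possibly equal, that share an edge and contain distinct edges $y\in f$ and $y'\in f'$ inside $U$. To count obstructions, start from $y$ and attach $f$ and $f'$. Each step has weight at most $\omega$, and some vertex outside $y$ must lie in $U$. So the expected number in $T$ is $O(\lambda\omega^2u/n)=O(u\omega^{-6})$. As before, except with probability $n^{-3u}$, a set $Z$ of $O(u)$ edges meets all of them.

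The edges of $T\setminus Z$ inside $U$ then form a $Z$-scattered set of size at least $\lambda/4$. With $j=1$, we get $\mu=\Omega(u^rp)=\Omega(Cu\log n)$. For large $C$, Theorem~\ref{thm:hit} applies and gives failure probability at most $2n^{-3u}$ on $\cG$. A union bound over the at most $n^u$ sets $U$ completes the proof.
\end{proof}

\section{Conclusion}
We have determined the order of the final size of the $H$-free process for every strictly $2$-balanced graph, and for every admissible hypergraph. The proof follows the greedy algorithm only on a sparse random sample, where the selected edges already exclude every large neighborhood. Several questions remain.
\begin{itemize}
\item Our argument does not give the leading constant, which is known for triangles~\cite{BK21,FGM20}. Does the number of edges, divided by $n^rp$, converge in probability for every admissible $H$?
\item For $r\ge3$, we need two edges of $H$ that share $r-1$ vertices. This excludes, for example, the Fano plane, where one star of large codegree gives no contradiction.
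\item Theorem~\ref{thm:hit} makes no reference to graphs. It may help to bound the final size of other random greedy processes, such as the one that avoids arithmetic progressions~\cite{BB16}.
\end{itemize}

\end{document}
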